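\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lep}{\preccurlyeq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{Hyperbolic lattice point counting at the spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{lattice points, operator norm, spectral gap, induction on scales}
\subjclass[2020]{Primary 11P21, 11N45, 22E40}

\begin{abstract} For every lattice in ${\rm SL}(n,\R)$, $n\geq 3$, and every pair of base points we count the elements of operator norm at most $T$ with relative error $T^{-n/2+\varepsilon}$. This saving grows linearly with the rank, equals the rate in the mean ergodic theorem, and is best possible for general lattices.
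\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result} In the Gau{\ss} circle problem for a disc of radius $R$, a single non-zero frequency contributes about $R^{1/2}$, and the full error term is conjectured to be hardly larger. Poisson summation yields only $O(R^{2/3})$, because the sharp cut-off must be smoothed. The hyperbolic plane shows the same gap. Selberg proved (see \cite[Section 12]{Iw}) that
\[
\#\{\gamma\in{\rm SL}_2(\Z)\mid \|\gamma\|\leq T\}=6T^2+O(T^{4/3}),
\]
whereas a single Maa{\ss} form contributes about $T$. Here one may use the Frobenius norm or the operator norm, since on ${\rm SL}_2(\R)$ they define the same family of balls. In higher rank the two families differ. We show that for the operator norm the gap then disappears.

From now on $\|g\|$ is the largest singular value of $g$. For a lattice $\Gamma\subseteq{\rm SL}_n(\R)$ and $z,w\in{\rm SL}_n(\R)$ put
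\[
\mathcal N_\Gamma(T;z,w):=\#\{\gamma\in\Gamma\mid\|z^{-1}\gamma w\|\leq T\}.
\]

\begin{theorem}\label{thm1} Let $n\geq3$ and let $\Gamma$ be any lattice in ${\rm SL}_n(\R)$. There is $c_\Gamma>0$ such that for $T\geq1$ and $\varepsilon>0$
\[
\mathcal N_\Gamma(T;z,w)=c_\Gamma T^{n(n-1)}+O_{\Gamma,\varepsilon}\big(T^{n(n-1)-\delta_n+\varepsilon}\big),\qquad\delta_n=\frac n2,
\]
uniformly for $z,w$ in any fixed compact set.
\end{theorem}

The first power saving in higher rank, $1/(n+1)$, is due to Duke, Rudnick and Sarnak \cite{DRS}. The general counting theorem of Gorodnik and Nevo \cite{GN} gives this value for the operator norm as well, and the refinements in \cite{GNY} gain at most a factor $2$. For ${\rm SL}_n(\Z)$ and the Frobenius norm, Blomer and Lutsko \cite{BL} obtained the savings
\[
1\quad(n=3),\qquad 6/5\quad(n=4),\qquad 1+1/\sqrt2+O(1/n)\quad (n\geq 5).
\]
Chatzakos, Dimakis and Katsivelos \cite{CDK} reached $\min(n/2,2)$ for almost all $z,w$. They also observed that at $z=w=1$ the saving for the Frobenius norm cannot exceed $2$.

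To our knowledge, Theorem \ref{thm1} is the first pointwise count in a norm ball with a saving that is unbounded in $n$. It implies that the shell $T<\|\gamma\|\leq T+h$ contains the expected number of lattice points once $h\geq T^{1-n/2+\varepsilon}$. The relative error $T^{-n/2}$ is the rate which property (T) gives in $L^2(\Gamma\backslash{\rm SL}_n(\R))$, so nothing is lost in passing to individual points. For suitable lattices it is also the contribution of a single automorphic form.

\begin{theorem}\label{thm2} For every $n\geq3$ there is a cocompact lattice $\Gamma\subseteq{\rm SL}_n(\R)$ with
\[
\limsup_{T\to\infty}\ T^{-n(n-1)+n/2}\int_{\Gamma\backslash{\rm SL}_n(\R)}\big|\mathcal N_\Gamma(T;1,w)-c_\Gamma T^{n(n-1)}\big|\,dw>0 .
\]
\end{theorem}

Thus $n/2$ is the optimal exponent in Theorem \ref{thm1}, in every rank at least two. We do not claim that it is optimal for each individual lattice, in particular not for ${\rm SL}_n(\Z)$. We obtain nothing new for $n=2$ or for the Frobenius norm.

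\subsection{The methods} We begin with a heuristic. The boundary of the ball lies in the hypersurface $\det(T^2-g^\top g)=0$, whose normal vectors at smooth points are matrices of rank one. Smoothing at scale $1/\tau$ should therefore involve mainly spectral parameters near a line. These have Plancherel mass $\tau^n$, compared with $\tau^{n(n+1)/2-1}$ for the Frobenius norm. There are two obstacles to exploiting this.

a) The ball has edges, where several singular values are close to $T$. Each of these singular values must be resolved at its own scale.

b) As explained in \cite{BL}, the pretrace formula requires pointwise bounds for very non-tempered automorphic forms. The generic bounds would restrict us to $\tau<T$, while we need $\tau=T^{n/2}$.

We do not use the spectral decomposition. In the spirit of Sarnak and Xue \cite{SX}, we replace b) by an upper bound for a counting problem: how many pairs of lattice points, viewed as quadratic forms $S,S'$, are such that $S-S'$ has several small eigenvalues? Proposition \ref{main} shows that in a wide range there are no more than volume predicts. Its proof is an induction on scales that alternates between two estimates. By Lemma \ref{gain}, a frequency of rank $r$ gains $Q^{-r}$ when the scale is changed by a factor $Q$. By Lemma \ref{loss}, using the induction hypothesis a factor $Q$ outside its range loses at most $Q^r$. Property (T) enters only at the end.

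Several ideas come from elsewhere. The link between rank and decay goes back to Howe \cite{Ho}, and the almost orthogonality in Lemma \ref{gain} resembles arguments for contact Anosov flows \cite{Ts}. Splitting pairs by their separation and rescaling is borrowed from restriction theory \cite{TVV}. Our anisotropic boxes are suggested by the orbit method \cite{NV}. Theorem \ref{thm2} uses a theta lift from ${\rm U}(1)$ in the manner of Kazhdan \cite{Ka}.

\section{Preliminaries}

\subsection{Some notation} Fix $n\geq3$ and $\Gamma$; implied constants may depend on both. Let $G={\rm SL}_n(\R)$ and $K={\rm SO}(n)$, and let $G^+$ be the group of matrices of positive determinant. We give $K$ and $\Gamma\backslash G$ volume $1$. Let $\mathcal P$ be the cone of positive definite matrices. We write $S[b]=b^\top Sb$ and $e_A(S)=e^{2\pi i\tr(AS)}$. The eigenvalues of a symmetric matrix $H$ are ordered so that $|\lambda_1|\leq\ldots\leq|\lambda_n|$. Put
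\[
\mathcal C=\{b\in{\rm GL}_n(\R)\mid\|b\|,\|b^{-1}\|\leq2\}.
\]
Replacing $H$ by $H[b]$ with $b\in\mathcal C$ changes each $|\lambda_i|$ by a bounded factor.

A \emph{scale vector} is a tuple $\tau=(\tau_1\geq\ldots\geq\tau_n\geq1)$. We put
\[
q(\tau)=\prod_i\tau_i,\qquad c(\tau)=q(\tau)^{5/6}\tau_1^{1/6},\qquad\ell(\tau)=\prod_i\tau_i^i,\qquad D_\tau=\diag(\tau_i^{1/2}),
\]
so that $\tau_1\leq c\leq q\leq\ell$. Let $B_\tau$ be the box of real $n\times n$ matrices $E$ with $|E_{ij}|\leq(\tau_i\tau_j)^{-1/2}$. Then $B_\tau B_\tau\subseteq nB_\tau$, and $B_\tau[p]\subseteq O(\|p\|^2)B_\tau$ for upper triangular $p$. The symmetric matrices in $B_\tau$ form a set of volume $\asymp q(\tau)^{-(n+1)/2}$. Estimating minors, we see that they satisfy
\begin{equation}\label{minors}
\prod_{i>k}|\lambda_i|\ll\prod_{i>k}\tau_i^{-1}\qquad(0\leq k<n).
\end{equation}

\subsection{Two classical results} Embed ${\rm SL}_2(\R)$ in the lower right corner of $G$. A unitary representation $\pi$ of $G$ without non-zero invariant vectors is tempered on this subgroup. Hence (\cite[Chapter V, \S3]{HT}, \cite{CHH}), if the ${\rm SO}(2)$-translates of each of $\zeta,\zeta'$ span a space of dimension at most $d$, then for $Z\gg1$
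\begin{equation}\label{decay}
\langle\pi(\diag(1,\ldots,1,Z,Z^{-1}))\zeta',\zeta\rangle\ll_\varepsilon d\,Z^{-1+\varepsilon}\|\zeta\|\|\zeta'\|.
\end{equation}

Next let $V_\nu(T)=\int_{\|g\|\leq T}(g^\top g)_{11}^{-\nu}\,dg$ and $\mathsf G(s)=\Gamma(s)/\Gamma(s+\frac{n+1}2)$. Substitute $S=g^\top g/T^2$ in Gindikin's beta integral over $0<S<1$ \cite[Theorem VII.1.7]{FK}. For $\Re s>\max(\frac{n-1}2,\Re\nu)$ this gives
\begin{equation}\label{beta}
\int_1^\infty V_\nu(T)T^{2\nu-2ns}\frac{dT}T=C\,\mathsf G(s-\nu)\prod_{j=1}^{n-1}\mathsf G\Big(s-\frac j2\Big)
\end{equation}
with a constant $C>0$. For $\nu=0$, Mellin inversion and a shift past the pole at $s=\frac{n-1}2$ yield
\begin{equation}\label{volume}
\vol\{\|g\|\leq T\}=c_\Gamma T^{n(n-1)}+O(T^{n(n-2)+\varepsilon}).
\end{equation}

\subsection{Symmetric matrices in boxes} Suppose that $|\lambda_i(H)|\leq1/\tau_i$ for all $i$. Diagonalize $H$ and take $b$ near $1$ with $|b_{ji}|\ll(\tau_j/\tau_i)^{1/2}$ for $j>i$. This shows that for a suitable constant $C$
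\begin{equation}\label{lower}
\meas\{b\in\mathcal C\mid H[b]\in CB_\tau\}\gg\prod_{i<j}(\tau_j/\tau_i)^{1/2}=\ell(\tau)q(\tau)^{-(n+1)/2}.
\end{equation}
We also need an upper bound.

\begin{lemma}\label{box} For symmetric matrices $H,H_1$, numbers $d_1,\ldots,d_n>0$ and $0\leq k\leq n$,
\[
\meas\big\{b\in\mathcal C\ \big|\ |(H[b]-H_1)_{ij}|\leq d_id_j\text{ for all }i,j\big\}\ll(d_1\cdots d_n)^{n-k}\prod_{i>k}|\lambda_i(H)|^{\frac{k+1}2-i}.
\]
\end{lemma}

\textbf{Proof.} We may assume that $m=n-k\geq1$, that $H$ is diagonal, and that $\Lambda=\diag(\lambda_{k+1},\ldots,\lambda_n)$ is invertible. Freeze the first $k$ rows of $b$ and absorb their contribution into $H_1$. What remains of $H[b]$ is $\Lambda[R]$, where $R$ lies in a fixed compact set of $m\times n$ matrices of rank $m$.

After a permutation of the coordinates, every symmetric matrix of rank $m$ equals $F[(1\ U)]$, where $F$ is symmetric of size $m$ and $U$ is an $m\times k$ matrix with entries in $[-1,1]$. Let
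\[
d\varpi=|\det F|^{(k-1)/2}\,dF\,dU.
\]
On the matrices of a given signature, this is the quotient of Lebesgue measure on $m\times n$ matrices by the corresponding orthogonal group. So $\varpi$ does not depend on the chart, and $S\mapsto S[b]$ multiplies it by $|\det b|^m$.

Every cube of side $2$ has $\varpi$-measure $O(1)$. Indeed, $F$ is then confined to a cube. If $k\geq1$ and $F$ has eigenvalues $\mu_i$, the integral over $U$ is
\[
\ll\prod_i|\mu_i|^{(k-1)/2}\min(1,|\mu_i|^{-k})\leq1.
\]
If $k=0$, write $\det F$ as a product of Schur complements and integrate $|\det F|^{-1/2}$ over the diagonal entries one at a time. By the transformation law, the box in the lemma therefore has $\varpi$-measure $\ll(d_1\cdots d_n)^m$.

It remains to bound the density, with respect to $\varpi$, of the image of Lebesgue measure under $R\mapsto\Lambda[R]$. By the transformation law we may work near $R=(1\ 0)$. Write $R=ul(1\ U)$ with $u$ upper unipotent and $l$ lower triangular, both near $1$. Since the $|\lambda_i|$ increase, $|\Lambda|^{1/2}u|\Lambda|^{-1/2}$ is near $1$. Hence $\Lambda[u]=\Lambda[l_0]$ for a lower triangular $l_0$ with diagonal entries near $1$. For fixed $u$, the map $l\mapsto F=\Lambda[l_0l]$ is injective with Jacobian $\asymp\prod_{i>k}|\lambda_i|^{i-k}$. As $|\det F|\asymp|\det\Lambda|$, the density is $\ll\prod_{i>k}|\lambda_i|^{k-i-(k-1)/2}$, which proves the lemma.

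\section{Pairs of lattice points}\label{pairs}

In this section a parameter $X$ tends to infinity along a sequence, and all other data may depend on $X$. The numbers $Y\geq1$ and the entries of scale vectors are at most $X^{O(1)}$. We write $U\lep V$ for $|U|\leq X^{o(1)}V$, and $U\approx V$ for $U\lep V\lep U$. \emph{Negligible} means $O_N(X^{-N})$ for every $N$. The letter $L$ denotes a quantity $X^{o(1)}$ tending to infinity, which may grow from line to line. Passing to subsequences, we may assume that a given parameter $\geq1$ is either $\approx1$ or at least $X^\eta$ for a fixed $\eta>0$. Since the sequences are arbitrary, all estimates are uniform.

We replace $\Gamma$ by $z^{-1}\Gamma z$, with $z$ in a fixed compact set. For a function $f$ on $\mathcal P$ let $\Theta f(g)=\sum_\gamma f(1[\gamma g])$. In $L^2(\Gamma\backslash G^+)$ we have
\[
\langle\Theta f,\Theta f'\rangle=\int f(S)\overline{f'(S')}\,d\m,\qquad\text{where}\quad\int\Omega\,d\m:=\sum_{\gamma\in\Gamma}\int_{G^+}\Omega(1[\gamma g],1[g])\,dg.
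\]
The measure $\m$ on $\mathcal P\times\mathcal P$ is invariant under $G^+$. Every pair of forms is fixed by a reflection, so $\m$ is invariant under all of ${\rm GL}_n(\R)$. We always write $H=S-S'$.

Let $\mathcal R_Y$ be the set of $S\in\mathcal P$ for which the $n-1$ largest eigenvalues, and $Y^2$ times the smallest, lie in $[1/L,L]$. Its unit neighbourhood has invariant volume $\lep Y^{n-1}$, so it is covered by $\lep Y^{n-1}$ translates of a fixed ball. The triangle inequality in $L^2$ gives
\begin{equation}\label{triv}
\m(\mathcal R_Y\times\mathcal R_Y)\lep Y^{2n-2}.
\end{equation}
We call a pair in $\mathcal R_Y\times\mathcal R_Y$ \emph{broad} if there are unit vectors $v,v'$ with
\[
S[v],\ S'[v']\leq LY^{-2},\qquad H[v]\leq-1/L,\qquad H[v']\geq1/L.
\]
Then $|\lambda_{n-1}(H)|\geq1/L$. Up to a change of $L$, broadness is preserved by $\mathcal C$. Let $\m_Y$ be $Y^{2-2n}$ times the restriction of $\m$ to broad pairs. For a scale vector $\sigma$ put
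\[
\mathcal M(Y,\sigma)=\ell(\sigma)\,\m_Y\{|\lambda_i(H)|\leq L/\sigma_i\text{ for all }i\}.
\]

\begin{prop}\label{main} If $c(\sigma)\lep Y$, then $\mathcal M(Y,\sigma)\lep1$.
\end{prop}

Let $\mathcal H(\beta)$ be the same statement, for all choices of $L$, with the bound $Y^\beta$ in place of $1$. By \eqref{triv}, $\mathcal H(2n)$ holds. We will decrease $\beta$ step by step.

\subsection{Oscillation} An \emph{amplitude of level $Y$} is a smooth function $W$ supported in $\mathcal R_Y$ such that each derivative of $b\mapsto W(S[b])$ at $b=1$, including the one of order zero, is $\lep1$ uniformly in $S$. Amplitudes on $\mathcal P\times\mathcal P$ are defined in the same way with the diagonal action. A \emph{frequency of type $t$ and rank $r$} is a matrix
\[
A=\diag(\pm t_1,\ldots,\pm t_r,0,\ldots,0),
\]
where $t$ is a scale vector with $t_r\geq X^\eta$ and $t_i=1$ for $i>r$.

\begin{lemma}\label{loc} Let $A$ be a frequency of type $t$ and $\Omega$ an amplitude on $\mathcal P\times\mathcal P$. Up to a negligible error,
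\[
\int\Omega\,e_A(H)\,d\m\lep\m\big(\supp\Omega\cap\{H\in LB_t\}\big).
\]
\end{lemma}

\textbf{Proof.} Moving a bounded frequency into $\Omega$, we may assume that $A=DJD$ with $D=D_t$ and $J=\diag(\pm1)$. The phase is $\tr(J\tilde H)$, where $\tilde H=DHD$. For $j\geq i$ let $\partial_{ji}$ be the vector field generated by $DE_{ji}D^{-1}$, where $E_{ji}$ is a matrix unit. It preserves $\m$, and its generator has norm at most $1$. Moreover $\partial_{ji}\tilde H=E_{ij}\tilde H+\tilde HE_{ji}$. So the first derivatives of the phase are the numbers $\pm2\tilde H_{ij}$, and all higher ones are $O(\|\tilde H\|)$. Integrating by parts $N$ times, we replace the integrand by a function that is $\lep(1+\|\tilde H\|)^{-N}$ and vanishes outside $\supp\Omega$. The lemma follows from this and \eqref{triv}.\\

We use the coordinates
\[
S=\begin{pmatrix}P&Px\\x^\top P&P[x]+y\end{pmatrix},\qquad x\in\R^{n-1},\quad y>0.
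\]
We call $S\in\mathcal R_Y$ \emph{standard} if $P\geq1/L$, in which case $x\lep1$ and $y\approx Y^{-2}$. A function supported on standard matrices is an amplitude exactly when all its derivatives in $(P,x,\log y)$ are $\lep1$. We then call it a standard amplitude. The \emph{zoom}
\[
(P,x,y)\mapsto(P,Z(x-x_0),Z^2y)
\]
is the map $S\mapsto S[b]$ with $b=\left(\begin{smallmatrix}1&-x_0\\&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&\\&Z\end{smallmatrix}\right)$. It preserves $\m$, and it preserves $e_A$ if $A$ is a frequency of rank less than $n$. Put
\[
\mathcal E(Y,A,W)=Y^{2-2n}\|\Theta(e_AW)\|^2.
\]

\begin{lemma}\label{gain} Let $A$ be a frequency of rank $r<n$, let $W$ be a standard amplitude of level $Y$, and let $1\leq Y_1\leq Y$. There is a standard amplitude $W_1$ of level $Y_1$ such that, up to a negligible error,
\[
\mathcal E(Y,A,W)\lep(Y_1/Y)^r\,\mathcal E(Y_1,A,W_1).
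\]
\end{lemma}

\textbf{Proof.} Fix $L$ such that $\|P^{\pm1}\|\leq L$ on $\supp W$, and choose $Z=X^{o(1)}$ with $\log L=o(\log Z)$. After a partition of unity and a translation of $x$, we may assume that $\|P-P_0\|\leq1/Z$ and $x\in[-1,1]^{n-1}$ on $\supp W$. Let $\varphi\geq0$ be smooth and supported in $[-1,1]^{n-1}$, with $\sum_{m\in\Z^{n-1}}\varphi(x-m)=1$. Put $W_m=W\varphi(Zx-m)$.

On the support of $W_m\otimes \overline{W}_{m'}$ we have
\[
(H_{in})_{i<n}=Px-P'x'=P_0(m-m')/Z+O(L/Z).
\]
If $t$ is the type of $A$, the matrices in $B_t$ have $|H_{in}|\leq X^{-\eta/2}$ for $i\leq r$. By Lemma \ref{loc}, the product $\langle\Theta(e_AW_m),\Theta(e_AW_{m'})\rangle$ is therefore negligible unless the first $r$ entries of $P_0(m-m')$ are $O(L)$. This leaves at most $L^{O(1)}Z^{2n-2-r}$ pairs $(m,m')$. Choose $m$ with $\|\Theta(e_AW_m)\|$ maximal and zoom by $Z$ about $m/Z$. Up to a negligible error we obtain
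\[
\mathcal E(Y,A,W)\leq L^{O(1)}Z^{-r}\mathcal E(Y/Z,A,W'),\qquad W'(P,x,y)=W\Big(P,\frac{x+m}Z,\frac y{Z^2}\Big)\varphi(x).
\]
The function $W'$ satisfies the same conditions on $P$ and $x$ as $W$, so we can repeat this $j=\lfloor\log(Y/Y_1)/\log Z\rfloor$ times. The result is a dilate of $W$ multiplied by $\prod_{i<j}\varphi(Z^{-i}x+x_i)$ for certain $x_i$. The derivatives of this product are bounded independently of $j$. Since $L^{O(j)}=X^{o(1)}$ and $Y/Z^j\approx Y_1$, the lemma follows.

\subsection{Leaving the range of the hypothesis}

\begin{lemma}\label{loss} Assume $\mathcal H(\beta)$. Let $t$ be a scale vector, $q=q(t)$ and $0<\rho\leq1$.

{\rm a)} Let $1\leq r<n$, $t_{r+1}=1$, $1\leq Q\leq t_1^{1/(6n)}$ and $Y=\rho\,c(t)/Q\geq1$. Then
\[
q^{(n+1)/2}\,\m_Y\{H\in LB_t\}\lep Q^r\rho^{2-n}Y^\beta.
\]

{\rm b)} Let $Y=\rho q\geq1$. Then for every symmetric matrix $H_1$
\[
q^{(n+1)/2}\,\m_Y\{H\in H_1+LB_t,\ |\det H|\leq L/(q\rho^2)\}\lep\rho^{(1-n)/2}Y^\beta.
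\]
\end{lemma}

\textbf{Proof.} To a broad pair we attach a scale vector $\sigma$, its \emph{class}. We put $\sigma_{n-1}=\sigma_n=1$. For $i\leq n-2$ we let $\sigma_i$ be the largest power of $2$ not exceeding $\min(4Y,\max(1,1/|\lambda_i|))$. Then $|\lambda_i|\lep1/\sigma_i$, and $|\lambda_i|\approx1/\sigma_i$ if $\sigma_i\leq Y$. There are $\lep1$ classes, so it suffices to treat one.

Let $\phi=c$ in case a) and $\phi=q$ in case b), viewed as functions of a scale vector. If $\phi(\sigma)\leq Y$, put $\sigma'=\sigma$ and $k=0$. Otherwise put $\sigma_i'=\min(\sigma_i,s)$, where $1\leq s\leq Y$ is chosen so that $\phi(\sigma')=Y$, and let $k=\#\{i\mid\sigma_i>s\}$. Then $1\leq k\leq n-2$. In all cases $c(\sigma')\leq Y$.

Let $\mathcal X$ be the set of pairs of class $\sigma$ that we wish to measure. For every $b\in\mathcal C$, the pairs with $(S[b],S'[b])\in\mathcal X$ have measure $\m(\mathcal X)$. They are broad and satisfy $|\lambda_i|\lep1/\sigma'_i$ for all $i$, and $|\lambda_i|\approx1/\sigma_i$ for $i>k$. Integrating over $b$ and applying Lemma \ref{box}, we get
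\begin{equation}\label{star}
\frac{q^{(n+1)/2}\,\m(\mathcal X)}{Y^{2n-2}}\lep q^{\frac{k+1}2}\prod_{i>k}\sigma_i^{i-\frac{k+1}2}\cdot\frac{\mathcal M(Y,\sigma')}{\ell(\sigma')}\lep u^{\frac{k+1}2}Y^\beta,\qquad u:=\frac q{q(\sigma')}.
\end{equation}

In case b) we have $u\lep\rho^{-2}$ if $k=0$, and $u=1/\rho$ otherwise. Both give the claim.

In case a), \eqref{minors} shows that $\prod_{i>k}t_i\lep\prod_{i>k}\sigma_i$. If $k=0$, this means $u\lep1$. If $k\geq1$, it gives $u\lep t_1^{\min(k,r)}s^{-k}$, while $c(\sigma')=Y$ means $u^5=(Q/\rho)^6s/t_1$. Hence
\[
u^{5k+1}\lep(Q/\rho)^{6k}\,t_1^{-\max(0,k-r)}\leq(Q^r\rho^{-k})^6,
\]
where for $k>r$ we used $Q^{6k}\leq t_1$. Since $(k+1)/2\leq(5k+1)/6$ and $k\leq n-2$, the claim follows from \eqref{star}.\\

Pairs that are not broad are handled by the following \emph{splitting}. Consider the pairs of standard matrices in $\mathcal R_{Y_1}$, and let $L_1=X^{o(1)}$ be sufficiently large. A smooth partition of unity in $(x,x')$ divides them into cells of two kinds.

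For each dyadic $\rho\in[L_1/Y_1,1]$ there are $\lep\rho^{1-n}$ cells on which $x$ lies in a cube of side $\rho$ and $\rho\ll|x-x'|\lep\rho$. The zoom by $1/\rho$ turns such a cell into a set of broad pairs of level $\rho Y_1$. Indeed, for $v=(-x,1)$ we have $S[v]=y$ and $S'[v]=P'[x'-x]+y'$, and likewise with the roles exchanged. The cut-off function of the cell has derivatives $\lep1$ after the zoom.

In addition there are $\lep Y_1^{n-1}$ cells on which $x$ and $x'$ lie in a common cube of side $\approx1/Y_1$. Zooming by $Y_1$ and using \eqref{triv}, we see that each of them has measure $\lep1$.

\subsection{Proof of Proposition \ref{main}} Assume $\mathcal H(\beta)$, and put
\[
\theta=\min\Big(\frac1{6n^2},\frac\beta{2n}\Big),\qquad\beta'=(1-\theta)\beta.
\]
We prove $\mathcal H(\beta')$. This suffices, since the iterates of $\beta\mapsto\beta'$ tend to $0$.

\emph{Step 1.} Let $A$ be a frequency of type $t$ and rank $1\leq r\leq n-2$ with $c(t)\lep Y$, and let $W$ be a standard amplitude of level $Y$. We claim that
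\begin{equation}\label{freq}
q(t)^{(n+1)/2}\,\mathcal E(Y,A,W)\lep(c(t)/Y)^r\,Y^{\beta'}.
\end{equation}
Write $q=q(t)$ and $c=c(t)$. Put $Q=c^\theta\leq t_1^{1/(6n)}$ and $Y_1=c/Q$. Then $Y_1\leq Y$ for large $X$, and Lemma \ref{gain} provides an amplitude $W_1$. We apply the splitting to $\|\Theta(e_AW_1)\|^2$ and use Lemma \ref{loc} on each zoomed cell. This gives
\[
\mathcal E(Y_1,A,W_1)\lep Y_1^{1-n}+\max_\rho\rho^{n-1}\m_{\rho Y_1}\{H\in LB_t\}.
\]
We have $q^{(n+1)/2}\leq c^{n-1}$. For $n\geq4$ this follows from $c\geq q^{5/6}$, and for $n=3$ we have $r=1$ and $c=q$. With Lemma \ref{loss}a) we obtain
\[
q^{(n+1)/2}\mathcal E(Y_1,A,W_1)\lep Q^{n-1}+Q^rY_1^\beta\ll Q^rc^{\beta'}.
\]
Multiplication by $(Y_1/Y)^r=Q^{-r}(c/Y)^r$ proves \eqref{freq}.

\emph{Step 2.} Let $c(\sigma)\lep Y$. Averaging over $\mathcal C$ and using \eqref{lower}, we find
\[
\mathcal M(Y,\sigma)\lep q(\sigma)^{(n+1)/2}\,\m_Y\{H\in LB_\sigma\}.
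\]
We now fix $L$. We majorize the set of broad pairs by $\lep1$ products $W\otimes W'$ of non-negative amplitudes, each supported within distance $L^{-10}$ of a broad pair $(S_0,S_0')$. We majorize $LB_\sigma$ by $\psi(D_\sigma HD_\sigma/L)$, where $\psi\geq0$ is a fixed Schwartz function whose Fourier transform has small support. Fourier inversion then gives, for one of these products,
\begin{equation}\label{fourier}
\mathcal M(Y,\sigma)\lep\int_{|A_{ij}|\leq(\sigma_i\sigma_j)^{1/2}}|I(A)|\,dA,\qquad I(A)=Y^{2-2n}\langle\Theta(e_AW),\Theta(e_AW')\rangle,
\end{equation}
where $A$ runs over symmetric matrices.

Sort these $A$ into $\lep1$ sets according to the dyadic sizes $t_1\geq\ldots\geq t_n$ of the numbers $1+|\lambda_i(A)|$, and consider one such set $\mathcal A$. We may assume that $t_i\geq X^\eta$ for $i\leq r$ and $t_i\approx1$ for $i>r$, and we replace the latter entries by $1$. Estimating minors gives $t_1\ll\sigma_1$ and $q(t)\ll q(\sigma)$. Hence
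\begin{equation}\label{cost}
c(t)\ll c(t)\big(q(\sigma)/q(t)\big)^{1/2}\ll c(\sigma)\lep Y.
\end{equation}
The matrices $A$ with $A[b]\in\mathcal A$ for some $b\in\mathcal C$ fill a set of volume $\lep\prod_i t_i^{n+1-i}$. Averaging over $b$ and applying Lemma \ref{box} with $k=n-r$, we get
\begin{equation}\label{volA}
\vol\mathcal A\lep q(\sigma)^{r/2}q(t)^{(n+1-r)/2}.
\end{equation}
If $r=0$, then $\mathcal A$ contributes $\lep1$ to \eqref{fourier}, by \eqref{triv}.

Let $r\geq1$, and take $A\in\mathcal A$ for which $I(A)$ is not negligible. After a rotation, and after moving the small eigenvalues into $W$ and $W'$, the matrix $A$ is a frequency of type $t$ and rank $r$. By Lemma \ref{loc}, the first $r$ columns of $H_0=S_0-S_0'$ are $O(L^{-10})$. As $|\lambda_{n-1}(H_0)|\geq1/L$, this forces $r\leq n-2$.

Let $v$ be the unit vector from the definition of broadness. Since $|H_0[v]|\geq1/L$ and $\|H_0\|\leq2L$, its last $n-r$ coordinates have length $\gg1/L$. A rotation of these coordinates fixes $A$ and makes $|v_n|\gg1/L$. For a unit vector $u$ with $u_n=0$, the Gram determinant of $u,v$ with respect to $S_0$ shows that $S_0[u]S_0[v]\gg L^{-4}Y^{-2}$, so $S_0[u]\gg L^{-5}$. Thus $W$ is standard after this rotation, and \eqref{freq} applies to it. The same holds for $W'$, with its own rotation. By Cauchy--Schwarz, \eqref{freq}, \eqref{volA} and \eqref{cost}, the contribution of $\mathcal A$ to \eqref{fourier} is
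\[
\lep\Big(\frac{q(\sigma)}{q(t)}\Big)^{r/2}\Big(\frac{c(t)}Y\Big)^rY^{\beta'}\lep Y^{\beta'}.
\]
This proves $\mathcal H(\beta')$ and hence the proposition.

\begin{cor}\label{cor1} Let $\tau$ be a scale vector with $\tau_n=1$, and let $q=q(\tau)$. Then
\[
q^{\frac{n+1}2+2-2n}\,\m\{S,S'\in\mathcal R_q\text{ standard},\ H\in LB_\tau\}\lep(q/\tau_1)^{1/2}.
\]
\end{cor}

\textbf{Proof.} Apply the splitting with $Y_1=q$. The cells of the second kind contribute $\lep q^{(n+1)/2+1-n}\leq1$. Consider a cell of the first kind after the zoom by $1/\rho$. There $|\det H|\lep1/(q\rho^2)$, the entries $H_{ij}$ with $i,j<n$ are unchanged, and $H_{in}\lep\min(1,\tau_i^{-1/2}/\rho)$. So $H$ lies in one of $\lep\rho^{-1}(q/\tau_1)^{1/2}$ translates of $B_\tau$. By Lemma \ref{loss}b) with $\beta=0$, each $\rho$ contributes
\[
\lep\rho^{n-1}\cdot\rho^{-1}(q/\tau_1)^{1/2}\cdot\rho^{(1-n)/2}\leq(q/\tau_1)^{1/2}.
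\]

\section{Lattice point count}

\subsection{Smooth pieces} We may assume that $T$ is large. For $g\in G$ with singular values $s_1\geq\ldots\geq s_n$ we now write $M=g/T$ and $H=1-M^\top M$. Let $\alpha_1\geq\ldots\geq\alpha_n>0$ have product $1$, and let $\tau$ be a scale vector with $\tau_n=1$. A \emph{piece of type $(\alpha,\tau)$} is a function
\[
f(g)=\mathbf 1_{H>0}\prod_{k=1}^n\varphi_k\big(\tau_{n-k+1}\cdots\tau_n\tr\wedge^kH\big)\prod_{k=1}^{n-1}\psi_k\Big(\frac{\tr\wedge^k(g^\top g)}{(\alpha_1\cdots\alpha_k)^2}\Big),
\]
with $\varphi_k,\psi_k$ in a fixed bounded subset of $C_c^\infty(0,\infty)$. It is smooth and bi-$K$-invariant. On its support $\Sigma$ we have $s_i\asymp\alpha_i$ and $\lambda_i(H)=1-s_i^2/T^2\asymp1/\tau_i$. Put
\[
V_\alpha=\prod_{i<j}\frac{\alpha_i}{\alpha_j},\qquad Y_\alpha=\Big(\frac{\alpha_{n-1}}{\alpha_n}\Big)^{1/2}.
\]
Haar measure has density $\prod_{i<j}\sinh\log(s_i/s_j)$ in the coordinates $\log s_i$, so
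\begin{equation}\label{volS}
\vol\Sigma\ll V_\alpha/\ell(\tau).
\end{equation}

\begin{prop}\label{piece} If $f$ is a piece of type $(\alpha,\tau)$ and $\ell(\tau)\ll Y_\alpha$, then
\[
\sum_{\gamma\in\Gamma}f(z^{-1}\gamma w)=\int_Gf(g)\,dg+O(T^\varepsilon V_\alpha/Y_\alpha).
\]
\end{prop}

\textbf{Proof.} Write $q=q(\tau)$ and $D=D_\tau$. Let $\mathcal U$ denote a set $G\cap(1+CB_\tau)$, where the constant $C$ may grow from line to line. With this convention $\mathcal U$ is closed under products and, by Cayley--Hamilton, under inverses. Let $\mathfrak u$ be the set of traceless matrices in $B_\tau$. By \emph{$\mathfrak u$-derivatives} we mean iterated left and right derivatives along elements of $\mathfrak u$.

\emph{Step 1: removing the symmetry.} Put $\tilde M=D(M-1)D$. Where $\tilde M$ is bounded, its $\mathfrak u$-derivatives are bounded. The arguments of the $\varphi_k$ are polynomials in $\tilde M$ with bounded coefficients, so the $\mathfrak u$-derivatives of $f$ are bounded there too. Let $\omega(g)=\omega_0(\tilde M)$, where $\omega_0\geq0$ is smooth, compactly supported, and equal to $1$ on a large fixed ball. Put
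\[
\omega^\natural(g)=\int_{K\times K}\omega(kgk')\,dk\,dk',\qquad f_0=f\omega/\omega^\natural .
\]
We study $\omega^\natural$ through the identity
\begin{equation}\label{rot}
D(kMk'-1)D=(DkD^{-1})\,\tilde M\,(D^{-1}k'D)+D(kk'-1)D.
\end{equation}
Call $(k,k')$ \emph{admissible} if $D^{-1}k'D$ is bounded and $kk'\in\mathcal U$. Then $DkD^{-1}$ is bounded as well. For any large values of the implied constants, the admissible pairs have measure
\[
\asymp\mu:=q^{-(n-1)/2}\prod_{i<j}(\tau_j/\tau_i)^{1/2}.
\]
Indeed, each of the two conditions defines a subset of $K$ that is covered by $O(1)$ translates of its part near $1$, where one computes in exponential coordinates. Applying \eqref{rot} to $M=\diag(s_i)/T$, we see that $\omega^\natural\gg\mu$ on $\Sigma$.

Conversely, let $g\in\Sigma\cap\supp\omega$. Then $DHD$ is bounded and positive definite with determinant $\asymp1$. So $H\asymp D^{-2}$ as quadratic forms, and similarly $1-MM^\top\asymp D^{-2}$. If also $kgk'\in\supp\omega$, the same holds for $kMk'$. Hence $D^{-1}k'D$ and $DkD^{-1}$ are bounded, and $(k,k')$ is admissible by \eqref{rot}. Using \eqref{rot} once more, we find that all $\mathfrak u$-derivatives of $\omega^\natural$ at $g$ are $O(\mu)$. We conclude that the $\mathfrak u$-derivatives of $f_0$ are $O(1/\mu)$, and that
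\begin{equation}\label{f0}
\int_{K\times K}f_0(kgk')\,dk\,dk'=f(g),\qquad\int_G|f_0|=\int_G|f|\ll V_\alpha/\ell(\tau).
\end{equation}

\emph{Step 2: matrix coefficients.} Use exponential coordinates on $G$, rescaled so that $\mathfrak u$ is comparable to the unit ball. The structure constants are bounded, so the group law is smooth near $1$ uniformly in $\tau$. Fix a real smooth bump of integral $1$ whose moments of orders $1,\ldots,N$ vanish, where $N$ is large in terms of $\varepsilon$. For $j=1,2,3$ let $\kappa_j(u)\,du$ be this bump, contracted by $T^{-j\varepsilon}$ and normalized to have integral $1$. Suppose that the $\mathfrak u$-derivatives of $F$ of order $l$ are $O_l(T^{O(1)+(j-1)l\varepsilon})$ near $1$. Then Taylor's formula gives $\int\kappa_jF=F(1)$, up to an arbitrarily large negative power of $T$. We suppress errors of this size.

Let $\pi$ be the right regular representation on $L^2(\Gamma\backslash G)$, and put
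\[
\xi_z(h)=\int_K\sum_{\gamma}\kappa_1(kz^{-1}\gamma h)\,dk.
\]
Unfolding, and applying the last remark to $f_0$ on both sides, we get from \eqref{f0}
\begin{equation}\label{unfold}
\sum_\gamma f(z^{-1}\gamma w)=\int_Gf_0(g)\langle\pi(g)\xi_w,\xi_z\rangle\,dg.
\end{equation}

Each $g\in\supp f_0$ equals $bab'$ with $b,b'\in\mathcal U$ and $a$ diagonal with entries $a_i\asymp\alpha_i$. To see this, consider the upper left block of $M$ formed by the indices for which $\tau_i$ exceeds a large constant. It is close to the identity. Use it for block Gaussian elimination, and then apply the singular value decomposition to its Schur complement. Thus
\[
\langle\pi(g)\xi_w,\xi_z\rangle=\langle\pi(a)\xi',\xi\rangle,\qquad\xi=\pi(b^{-1})\xi_z,\quad\xi'=\pi(b')\xi_w.
\]
Write $a=a_0a'a_0$ with $a_0=q^{1/n}\diag(1,\ldots,1,1/q)$. Since $q\leq\ell(\tau)\ll Y_\alpha$, the entries of $a'$ decrease up to bounded factors. Let $d,d'$ be any diagonal matrices with this property. Decompose $u$ near $1$ as $u=\bar up$, with $\bar u$ lower unipotent and $p$ upper triangular. Then
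\[
dud'=(d\bar ud^{-1})\,dd'\,(d'^{-1}pd'),
\]
and both conjugations increase entries by at most a bounded factor. Hence the derivatives in $u$ of a matrix coefficient at $dud'$ are controlled by the $\mathfrak u$-derivatives of the two vectors. We may therefore insert first $\kappa_2$ to the right of $a'$, and then $\kappa_3$ to its left. This yields
\begin{equation}\label{insert}
\langle\pi(g)\xi_w,\xi_z\rangle=\langle\pi(a')\zeta',\zeta\rangle,\qquad\zeta=\pi(\kappa_3)\pi(a_0^{-1})\xi,\quad\zeta'=\pi(\kappa_2)\pi(a_0)\xi'.
\end{equation}
Both $\zeta$ and $\zeta'$ have integral $1$.

\emph{Step 3: the norms.} We claim that
\begin{equation}\label{norm}
\|\zeta\|^2,\ \|\zeta'\|^2\ll T^{O(\varepsilon)}(q/\tau_1)^{1/2}.
\end{equation}
The automorphism $h\mapsto(h^\top)^{-1}$ preserves $K$ and $\mathcal U$, inverts $a_0$ and maps $\Gamma$ to another lattice. So it suffices to treat $\zeta$. We have $\zeta(h)=\sum_\gamma\Phi(z^{-1}\gamma h)$ with $\Phi(h)=\int\kappa_3(u)\Psi(hu)\,du$. Here $\Psi$ is left $K$-invariant, is supported in $K\mathcal Ua_0$, and has $\|\Psi\|_1\ll1$. For $h\in\supp\Phi$, the matrix $S=q^{-2/n}h^\top h$ lies in the set $\mathcal T$ of standard matrices in $\mathcal R_q\cap(1+CB_\tau)$, where a constant can be taken for $L$.

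Write $u=\bar up$ as before. Let $h\bar u\in Kp_0$ with $p_0$ upper triangular, so that $p_0$ has modulus $\asymp q^{n-1}$. The Iwasawa integration formula gives $\int|\Psi(h\bar up)|\,dp\ll q^{1-n}$ for right Haar measure $dp$. The upper triangular part of $\mathfrak u$ has volume $\asymp q^{-(n+1)/2}$. Hence
\[
\|\Phi\|_\infty\ll T^{O(\varepsilon)}q^{\frac{n+1}2+1-n}.
\]
Define $\m'$ like $\m$, but with $q^{-1/n}G$ in place of $G^+$. Then $\|\zeta\|^2\leq\|\Phi\|_\infty^2\,\m'(\mathcal T\times\mathcal T)$. For a standard $S$, the upper triangular $p\in G$ near $1$ with $S[p]\in\mathcal T$ have measure $\ll q^{-(n+1)/2}$. Averaging over $p$, and then over dilations in $[1,2]$, we obtain
\[
\m'(\mathcal T\times\mathcal T)\ll q^{-(n+1)/2}\,\m\{S,S'\in\mathcal R_q\text{ standard},\ S-S'\in CB_\tau\}.
\]
Corollary \ref{cor1} with $X=T$ now gives \eqref{norm}.

\emph{Step 4: the spectral gap.} Write $a'=a''\diag(1,\ldots,1,Z,Z^{-1})$, where $Z\asymp Y_\alpha/q$ and $a''$ commutes with the lower right ${\rm SL}_2(\R)$. The generator of ${\rm SO}(2)$ lies in $\tau_{n-1}^{1/2}\mathfrak u$. So we may discard from $\zeta$ and $\zeta'$ the ${\rm SO}(2)$-weights of absolute value greater than $T^{4\varepsilon}\tau_{n-1}^{1/2}$. We apply \eqref{decay} to $\zeta-1$ and $\pi(a'')\zeta'-1$, and use \eqref{norm}. This gives
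\[
\langle\pi(a')\zeta',\zeta\rangle-1\ll T^{O(\varepsilon)}\tau_{n-1}^{1/2}\Big(\frac q{\tau_1}\Big)^{1/2}\frac q{Y_\alpha}\leq T^{O(\varepsilon)}\frac{\ell(\tau)}{Y_\alpha},
\]
where the last step uses $n\geq3$. Together with \eqref{insert}, \eqref{unfold} and \eqref{f0}, this proves the proposition.

\subsection{Proof of Theorem \ref{thm1}} A smooth dyadic partition of unity in the quantities $\tr\wedge^k(g^\top g)$ splits the ball into $O((\log T)^{n-1})$ parts with weights $\chi_\alpha$. On each of them $s_i\asymp\alpha_i\ll T$. We have
\[
\frac{V_\alpha}{Y_\alpha}=\alpha_{n-1}^{-1/2}\prod_{i<n}\alpha_i^{2(n-i)-1/2}\ll T^{n(n-1)-n/2},
\]
because each $\alpha_i$ occurs with a positive total exponent. In view of \eqref{volume}, it suffices to show that the lattice sum and the integral of $\chi_\alpha\mathbf 1_{\|g\|\leq T}$ differ by $O(T^\varepsilon V_\alpha/Y_\alpha)$. Both are $O(V_\alpha)$, since $\Gamma$ is discrete. So we may assume that $Y_\alpha$ is large, and then $\lambda_n(H)\asymp1$.

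A dyadic partition of unity in the quantities $\tr\wedge^kH$ writes $\chi_\alpha\mathbf 1_{H>0}$ as a sum of non-negative pieces. Only $O((\log T)^n)$ of them meet the set $\prod_i\lambda_i^i\geq1/Y_\alpha$, and Proposition \ref{piece} applies to each of these. The remainder lies between $0$ and $\chi_\alpha$, and it vanishes unless $H\geq0$ and $\prod_i\lambda_i^i<1/Y_\alpha$.

For such $g$ consider the radii $T_j=T(1+2^{-j})^{1/2}$ with $0\leq j\leq\lceil\log_2Y_\alpha\rceil$. Replacing $T$ by $T_j$ replaces $\lambda_i$ by a number $\asymp\lambda_i+2^{-j}$. The product $\prod_i(\lambda_i+2^{-j})^i$ is at least $1$ for $j=0$, is $O(1/Y_\alpha)$ for the last $j$, and changes by a bounded factor at each step. So it is $\asymp1/Y_\alpha$ for some $j$. The remainder is therefore majorized by $O((\log T)^{n+1})$ pieces for the radii $T_j$, each with $\ell(\tau)\asymp Y_\alpha$. By \eqref{volS} and Proposition \ref{piece}, its integral and its lattice sum are both $O(T^\varepsilon V_\alpha/Y_\alpha)$. Theorem \ref{thm1} follows.

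\subsection{Proof of Theorem \ref{thm2}} Let $\vartheta=2^{1/4}$ and $E=\mathbb Q(\vartheta)$, with the involution $\bar\vartheta=-\vartheta$. The unitary group of the form $\bar x^\top y$ on $E^n$ has real points ${\rm GL}_n(\R)\times{\rm U}(n)$. Hence
\[
\Gamma_0=\{\gamma\in{\rm SL}_n(\Z[\vartheta])\mid\bar\gamma^\top\gamma=1\}
\]
is a cocompact lattice in $G$. The unit $\epsilon=(1+\vartheta)^2/(1-\vartheta)^2>1$ satisfies $\epsilon\bar\epsilon=1$. So $\Gamma_0\times\epsilon^{\Z}$ preserves the lattice $\Z[\vartheta]^n$ and the rational symplectic form $\tr_{E/\mathbb Q}(\vartheta\bar x^\top y)$.

The corresponding Weil representation acts on $\mathcal S(\R^n\times\R^n)$. Up to scalars of modulus $1$, the group $G^+$ acts in the first variable by $\Phi(u)\mapsto(\det g)^{-1/2}\Phi(g^{-1}u)$, and ${\rm U}(n)$ acts in the second variable and fixes a Gaussian $\Phi_2$. We use two standard facts (see \cite{We} and \cite[Chapters I, II]{Ig}). A theta functional with rational characteristic transforms by scalars of modulus $1$ under a subgroup of finite index in the integral symplectic group. On a given Gaussian, it is non-zero for some rational characteristic.

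Inserting $\Phi_2$ in the second variable, we obtain a tempered distribution $\mathcal D$ on $\R^n$ with $\mathcal D(e^{-\pi|u|^2})\neq0$. It transforms by a unitary character under a subgroup of finite index in $\Gamma_0\times\epsilon^{\Z}$. Lattices in $G$ have finite abelianization, so $\mathcal D$ is invariant under a subgroup $\Gamma$ of finite index in $\Gamma_0$. Up to a unitary character, $\mathcal D$ is periodic under the unitary dilations. Replacing it by a suitable Fourier coefficient, we may assume that it is homogeneous of degree $-2\nu$ with $\Re\nu=n/4$.

Then $\phi(g)=\mathcal D(e^{-\pi|g^{-1}u|^2})$ is a smooth function on $\Gamma\backslash G/K$ with $\phi(1)\neq0$. A radial distribution of degree $-2\nu$ is a multiple of $|u|^{-2\nu}$. Therefore
\[
\int_K\phi(hkg)\,dk=\phi(h)\int_{S^{n-1}}|gu|^{-2\nu}\,du
\]
with the uniform probability measure on the sphere. The last integral is not identically $1$, so integration over $h$ shows that $\int_{\Gamma\backslash G}\phi=0$. Unfolding now gives
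\[
\int_{\Gamma\backslash G}\big(\mathcal N_\Gamma(T;1,w)-c_\Gamma T^{n(n-1)}\big)\phi(w)\,dw=\int_{\|g\|\leq T}\phi(g)\,dg=\phi(1)V_\nu(T).
\]
Since $n/4<(n-1)/2$, the right-hand side of \eqref{beta} has a pole at $s=(n-1)/2$. Hence $V_\nu(T)$ is not $o(T^{n(n-1)-n/2})$. As $\phi$ is bounded, Theorem \ref{thm2} follows.

\end{document}
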